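\documentclass[english]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\rm{(\roman*)}}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathrm{H}}
\renewcommand{\k}{\mathrm{k}}
\newcommand{\Gm}{\mathbb{G}_\mathrm{m}}
\newcommand{\Ga}{\mathbb{G}_\mathrm{a}}
\newcommand{\kb}{\overline{\kappa}}
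\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\title[Linearization and equivariant forms of affine three-space]{Linearization of finite group actions\\ and equivariant forms of affine three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic zero, every finite group of polynomial automorphisms of $\A^3$ that has no abelian subgroup of index at most two is conjugate to a subgroup of $\GL_3$. This solves the linearization problem in dimension three for all non-solvable finite groups, and for all finite groups with a faithful irreducible representation of degree three. More generally, a form of $\A^3$ with a faithful action of such a group is equivariantly isomorphic to a representation. In particular, these actions have a unique equivariant real form. The proof combines the equivariant minimal model program with the topology of the cone at infinity and a degree estimate for locally nilpotent derivations.
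\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\k$ be a field of characteristic zero and let $G$ be an algebraic $\k$-group acting on a $\k$-variety $X$. A \emph{$(\k,G)$-form} of $X$ is a $G$-variety over $\k$ that becomes equivariantly isomorphic to $X$ over $\overline\k$. The action is \emph{linearizable} if $X$ is equivariantly isomorphic to a representation of $G$.

Lucchini Arteche and Terpereau \cite{LAT25} proved that a variety of complexity one under a connected reductive real group has finitely many equivariant real forms. They also point out that this fails in every higher complexity. There, the first variety to consider is affine space, where the study of forms is part of the linearization problem. Indeed, a descent datum is a semilinear action of a finite group, and the corresponding form is trivial exactly when this action can be made linear.

On $\A^2$, all reductive group actions are linearizable and all forms are trivial \cite{Kam75,Kam79}. On $\A^4_\C$ there are non-linearizable actions \cite{Sch89}, even of the symmetric group $S_3$ \cite{FMJ02}. In dimension three, linearization over $\C$ was proved for semisimple groups in \cite{KP85}, for $\Gm$ in \cite{KKMR97}, and for all non-finite reductive groups by Kraft and Russell \cite{KrR14}, who ask about finite groups. Similarly, Koras and Russell \cite{KoR13} showed that a form of $\A^3$ is trivial if a reductive group of positive dimension acts faithfully on it. The results known for finite groups assume something about the action. It is linearizable if it fixes a variable \cite{KrR14}, or if it consists of tame automorphisms \cite{LP21}.

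\smallskip

Our main result requires only a condition on the abstract group.

\begin{theorem}[see Theorem~\ref{th: semilinear}]\label{main A}
Let $\k$ be a field of characteristic zero and let $G\subset\Aut(\A^3_\k)$ be a finite subgroup with no abelian subgroup of index at most two. Then $G$ is conjugate in $\Aut(\A^3_\k)$ to a subgroup of $\GL_3(\k)$.
\end{theorem}

The hypothesis holds for every non-solvable group and for every non-abelian group of odd order. Among the finite subgroups of $\GL_3(\C)$, it holds exactly for the irreducible ones, primitive or not, and for those acting on a stable plane with tetrahedral, octahedral or icosahedral projective image. Combining the theorem with \cite[Th.~1]{KrR14} gives the following.

\begin{corollary}
If a complex reductive group has a faithful non-linearizable action on $\A^3_\C$, then it is finite and has an abelian subgroup of index at most two.
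\end{corollary}

The proof allows semilinear automorphisms. It therefore also extends the theorem of Koras and Russell to finite groups.

\begin{theorem}[Theorem~\ref{th: forms}]\label{main B}
Let $\k$ be a field of characteristic zero and let $G$ be a finite $\k$-group such that $G(\overline\k)$ has no abelian subgroup of index at most two. Let $X$ be a $\k$-variety with a faithful $G$-action such that $X_{\overline\k}\simeq\A^3_{\overline\k}$. Then $X$ is equivariantly isomorphic to a representation of $G$. In particular $X\simeq\A^3_\k$. Moreover, $X$ has exactly one $(\k,G)$-form up to isomorphism.
\end{theorem}

Here is an outline of the proof. We run the equivariant minimal model program on a compactification of $X=\A^3$. Since the canonical divisor is supported at infinity, the boundary cannot be contracted entirely. After perturbing the polarization we reach one of three situations (\S\,\ref{sec: mmp}).

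In the first, the group preserves a fibration by affine lines. Two incompatible degree estimates show that it has no degenerate fibers (\S\,\ref{sec: lines}). In the second, the group preserves a fibration by planes or quadrics, whose degenerations are controlled topologically (\S\,\ref{sec: surfaces}). In the third, $X$ is the complement of one prime divisor in a singular Fano threefold, and so is a contractible smoothing of a cone. We show that the class group of this cone is a direct sum of local contributions and is generated by two elements. This leaves almost no room for symmetry, and determines the cone (\S\,\ref{sec: fano}).

Minimal models of compactifications have been used to study affine threefolds by Kishimoto \cite{Kis06}. Fano cones arising from compactifications of $\C^n$ are studied by different methods in \cite{LZ}.

\begin{remark}
We make no claim about groups with an abelian subgroup of index at most two, such as cyclic groups. The reduction of \S\,\ref{sec: mmp} holds for every finite group, but each of the three subsequent sections needs the hypothesis.
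\end{remark}

\subsection*{Notation and setting}
Until \S\,\ref{sec: forms}, $L$ is a subfield of $\C$, $R=L[x,y,z]$ and $X=\Spec R$. We fix a finite group $\Gamma$ of ring automorphisms of $R$. It preserves $L$, and $G\subset\Gamma$ denotes the subgroup acting trivially on $L$. We call $\Gamma$ \emph{linearizable} if the $L$-algebra $R$ is generated by a $\Gamma$-stable $L$-subspace of dimension three. Stable subspaces have stable complements, by averaging a projector.

We write $G^+$ for the subgroup of $G$ generated by the elements of odd order. It has no subgroup of index two, hence no orbit of length two, and its characters have odd order. Arguments involving only $G$ are carried out after extending scalars to $\C$, without change of notation.

The logarithmic Kodaira dimension is denoted by $\kb$. We follow \cite{KM98} for singularities of pairs and \cite{Fre17} for locally nilpotent derivations.

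\section{Preliminaries on finite group actions}

We use three standard facts.
\begin{enumerate}
\item If a $p$-group $\Pi$ acts on $\A^3_\C$, then its fixed scheme is smooth and, by Smith theory, acyclic modulo $p$ \cite[Ch.~III]{Bre72}. It is thus nonempty and irreducible. It is a reduced point if it has dimension zero, and an affine line if it has dimension one.
\item If a finite group of $\C$-automorphisms of $\C(X)$ preserves a divisorial valuation, then its inertia subgroup is central.
\item If such a group preserves a valuation with residue field $\C$, then it is abelian.
\end{enumerate}
The last two hold because, in residue characteristic zero, inertia embeds in the group of homomorphisms from the value group to $\C^\times$.

\begin{lemma}\label{lem: Gplus}
If $G^+$ is abelian, then $G$ has an abelian subgroup of index at most two.
\end{lemma}

\begin{proof}
Here $G^+$ has odd order and $G=G^+\rtimes S$, where $S$ is a Sylow $2$-subgroup. Suppose first that $G$ fixes a point, so that it embeds in $\GL_3(\C)$. By It\^o's theorem the degrees of its irreducible representations divide $|S|$. Hence $G\subset\GL_2(\C)\times\C^\times$. The image of $G$ in $\PGL_2(\C)$ is not $A_4$, $S_4$ or $A_5$, because $G^+$ is abelian. So it is cyclic or dihedral, and the conclusion follows.

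Suppose that $G$ has no fixed point, and let $\Pi\neq1$ be a Sylow subgroup of $G^+$. The variety $X^\Pi$ is $G$-stable, so it is neither a point nor a line. It is therefore an irreducible surface, and $\Pi$ is central by (ii). Thus $G=G^+\times S$. Since $S$ has a fixed point, the first case applies to it.
\end{proof}

\begin{lemma}\label{lem: flags}
Assume that $G^+$ is not abelian. Let $E$ be a $G^+$-stable prime divisor on a model of $X$, and let $Z$ be a $G^+$-stable irreducible curve on a normal model of $E$. Then $G^+$ fixes no point of the smooth projective model of $Z$. If $Z$ is rational, then $G^+$ acts on this model through $A_4$ or $A_5$, and all orbits have length at least four.
\end{lemma}

\begin{proof}
A fixed point would give a stable valuation with residue field $\C$, contrary to (iii). A non-cyclic finite subgroup of $\PGL_2(\C)$ with no subgroup of index two is $A_4$ or $A_5$.
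\end{proof}

\section{Equivariant compactifications}\label{sec: mmp}

In this section $\Gamma$ is arbitrary. Let $\Lambda\subset R$ be an $L$-subalgebra that is algebraically closed in $R$, and let $K$ be its fraction field. Then $X_K=\Spec(R\otimes_\Lambda K)$ is a smooth, geometrically integral affine $K$-variety.

\begin{definition}
Such a subalgebra is \emph{admissible} if it is $\Gamma$-stable and $\kb(X_K)=-\infty$.
\end{definition}

The subalgebra $L$ is admissible. We fix an admissible $\Lambda$ of maximal transcendence degree, which is at most two. If it is one, then $\Lambda=L[t]$ by \cite{AEH72}, and we choose $t$ so that $Lt$ is $\Gamma$-stable.

\begin{proposition}\label{prop: mmp}
Assume that $\Lambda=L$ or $\Lambda=L[t]$. Then $X_K$ has a $\Gamma$-equivariant normal projective compactification $V$ over $K$ whose boundary $E$ is a geometrically irreducible ample divisor, such that $(V,E)$ is plt and
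\[
K_V+E\sim-aE\qquad\text{for some integer }a\geq1.
\]
\end{proposition}

\begin{proof}
Embed $X$ equivariantly in an affine space, take its closure in $\P^N_\Lambda$, and resolve equivariantly. We obtain a smooth variety $Y$, projective over $\Lambda$, in which $X$ is the complement of a simple normal crossing divisor $D=\sum D_i$. There is a $\Gamma$-invariant $\Q$-divisor $H=\sum h_iD_i$, with all $h_i>0$, that is ample over $\Lambda$. On every model we take the divisor of $dx\wedge dy\wedge dz$ as canonical divisor, and we write $K_Y+D=-\sum a_iD_i$.

By abundance in dimension at most three, $K_Y+D$ is not pseudo-effective over $\Lambda$. Run the $\Gamma$-equivariant $(K_Y+D)$-minimal model program over $\Lambda$ with scaling of $H$; see \cite{Pro21}. It ends with a dlt pair $(Y',D')$ and a $\Gamma$-Mori fibration $Y'\to B$. Let $V$ be its generic fiber and put $F=V\setminus D'$.

\smallskip
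\emph{Step 1: $L(B)=K$, $F=X_K$ and $\mathcal O(F)^\times=K^\times$.}
The divisor $K_{Y'}+D'$ is supported on $D'$ and is anti-ample on $V$. So $D'$ meets $V$, and it is ample on $V$ because the invariant relative Picard number is one. Thus $F$ is normal and affine. All its prime divisors come from $X$. As $R$ is factorial, it follows that
\[
\mathcal O(F)=R[S^{-1}],\qquad\text{where } S=R\cap\mathcal O(F)^\times .
\]
In particular $F$ is smooth. A logarithmic pluricanonical form on $F$ gives a section of a positive multiple of $(K_{Y'}+D')|_V$, so $\kb(F)=-\infty$.

Let $\Lambda'$ be the algebraic closure of $L[S]$ in $R$, with fraction field $K'$. It is $\Gamma$-stable and contains $\Lambda$. Generators of $\mathcal O(F)^\times/L(B)^\times$ define a morphism from $F$ to a torus over $L(B)$. The closure of its image has $\kb\geq0$, and the components of its geometric generic fiber are obtained from $X_{K'}$ by extension of scalars. Subadditivity of $\kb$ in dimension at most three \cite[Cor.~1.5]{Fuj17} gives $\kb(X_{K'})=-\infty$. By maximality $\Lambda'=\Lambda$. Hence $S=\Lambda\setminus\{0\}$, which proves the three assertions.

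\smallskip
\emph{Step 2: the components of $D'$ meeting $V$ maximize $a_i/h_i$ among the $D_i$ dominating $\Spec\Lambda$.}
Let $\lambda>0$ be the last scaling parameter. The divisor $\sum(\lambda h_i-a_i)D_i$, pushed forward to $V$, is numerically trivial. It is therefore $\Q$-linearly trivial, since $V$ is of Fano type. By Step~1 there is no linear relation between the boundary components of $V$. So $a_i=\lambda h_i$ for each of them.

Every step of the program is $(K_Y+D+\lambda H)$-non-positive. By the negativity lemma, $K_Y+D+\lambda H$ is thus effective on the generic fiber of $Y\to\Spec\Lambda$. This means that $a_i\leq\lambda h_i$ for every dominant $D_i$.

\smallskip
\emph{Step 3: breaking the tie.}
A dlt log Fano pair with nonzero reduced boundary has a unique minimal log canonical center \cite[Th.~6.6]{Amb03}. That of $(V,D'|_V)$ is thus $\Gamma$-stable. The map $Y'\dashrightarrow Y$ is an isomorphism at its generic point, since discrepancies strictly increase over the locus modified by the program \cite[Lem.~3.38]{KM98}. So this center corresponds to a smooth $\Gamma$-stable stratum $Z$ of $D$, and $a_i=\lambda h_i$ whenever $Z\subset D_i$.

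Let $p$ be the blow-up of $Y$ along $Z$, and let $E=p^{-1}(Z)$. Replace $H$ by $p^*H-\varepsilon E$, which is ample for small $\varepsilon>0$. The ratio attached to $E$ is now
\[
\frac{\sum_{Z\subset D_i}a_i}{\sum_{Z\subset D_i}h_i-\varepsilon}>\lambda,
\]
and the other ratios are unchanged. Run the program again from this model. By Steps~1 and~2, the new $V$ is a compactification of $X_K$ whose only boundary component is $E$.

A dlt pair with irreducible boundary is plt. The divisor $E$ is normal, and it is geometrically connected because it is ample. It is therefore geometrically irreducible. Finally $a\geq1$ because $-(K_V+E)$ is ample.
\end{proof}

\emph{In the next three sections we assume that $G^+$ is not abelian.}

\section{The case of fibrations by lines}\label{sec: lines}

Assume that $\Lambda$ has transcendence degree two. Then $X_K\simeq\A^1_K$. So $\Lambda$ is the kernel of a locally nilpotent derivation $\partial$ of $R$ with $\partial x,\partial y,\partial z$ coprime, and $\partial$ is unique up to $L^\times$. By Miyanishi's theorem $\Lambda=L[f,g]$; see \cite[Ch.~5]{Fre17}. By \cite[Th.~1]{DK09}, the ideal $\Lambda\cap\partial R$ of $\Lambda$ is principal. Let $h$ be a generator and choose $s\in R$ with $\partial s=h$.

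We bound the degree of $h$ from above without using the group, and from below using it.

\begin{lemma}\label{lem: divisibility}
If $r\in R$ and $\partial^{n+1}r=0$, then $h^n$ divides $(\partial^nr)^2$.
\end{lemma}

\begin{proof}
We may assume that $\partial^nr\neq0$. Let $\varpi$ be a prime factor of $h$ in $\Lambda$. It stays prime in $R$, because $\Lambda$ is factorially closed. Put $\mathcal O=\Lambda_{(\varpi)}$, with residue field $\kappa$, and $R'=R\otimes_\Lambda\mathcal O$.

The domain $R'/\varpi$ has transcendence degree one over $\kappa$. The derivation induced on it is nonzero and kills the class $\bar s$, so $\bar s$ is algebraic over $\kappa$. Moreover $\bar s\notin\kappa$. Otherwise $s=c+\varpi s'$ with $c\in\mathcal O$ and $s'\in R'$, and $\partial s'=h/\varpi$ contradicts the choice of $h$.

Thus $s$ takes two different values at smooth points of the geometric special fiber of $\Spec R'\to\Spec\mathcal O$. By Hensel's lemma these points lift to $\mathcal O$-homomorphisms $\xi_1,\xi_2$ from $R'$ to the valuation ring of an algebraically closed valued extension of $K$, with $|\xi_1(s)-\xi_2(s)|=1$.

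Since $R\otimes_\Lambda K=K[s]$, we can write $r=c\prod_{i=1}^n(s-\alpha_i)$, with $c\in K$ and $\alpha_i$ algebraic over $K$. The polynomial $\exp(T\partial)(r)=c\prod(s+hT-\alpha_i)$ lies in $R'[T]$. Taking Gauss norms gives
\[
|c|\prod_{i=1}^n\max\bigl(|h|,\,|\xi_j(s)-\alpha_i|\bigr)\leq1\qquad(j=1,2).
\]
For each $i$, one of the two numbers $|\xi_j(s)-\alpha_i|$ is at least $1$. Multiplying the two inequalities gives $|c|^2|h|^n\leq1$. As $\partial^nr=n!\,c\,h^n$, we get $|\partial^nr|^2\leq|h|^n$.
\end{proof}

\begin{proposition}\label{prop: lines}
If $\Lambda$ has transcendence degree two, then $\Gamma$ is linearizable.
\end{proposition}

\begin{proof}
The finite group $\Gamma$ fixes a vertex of the Bass--Serre tree of the amalgam $\Aut_L(\Lambda)$. As in \cite{Kam75,Kam79}, we may therefore assume that $Lf+Lg$ is $\Gamma$-stable. The actions of $G$ on this plane and on $L\partial$ define a homomorphism $G\to\GL_2\times\Gm$. It is injective, since its kernel is finite and acts on $\A^1_K$ by translations. As $G^+$ is not abelian, its image in $\PGL_2$ is not cyclic, so it is $A_4$ or $A_5$.

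Suppose that $h$ has degree $e>0$ as a polynomial in $f,g$. Its top homogeneous part $h_e$ is semi-invariant under $G$. Hence $e\geq4$, and each root of $h_e$ in $\P^1(\C)$ has multiplicity at most $e/4$.

From now on degrees refer to $x,y,z$, and $dx,dy,dz$ have degree one. After a general linear change we have $\deg f=\deg g=d$. Put $\delta=\deg(df\wedge dg)\leq2d$. The Jacobian derivation of $(f,g)$ is a multiple of $\partial$ by an element of $R$, so $\partial$ raises degrees by at most $\delta-3$. Take $r\in\{x,y,z\}$ outside $\Lambda$, and let $n\geq1$ be maximal with $\partial^nr\neq0$. Lemma~\ref{lem: divisibility} gives $n\deg h\leq2+2n(\delta-3)$, so
\begin{equation}\label{eq: upper}
\deg h\leq2\delta-4 .
\end{equation}

The lower bound is a case of the Shestakov--Umirbaev inequality \cite{SU04}, which we prove as in \cite{Ven11}. If the leading forms $\bar f,\bar g$ are not proportional, then $h_e(\bar f,\bar g)\neq0$ and $\deg h=ed\geq2\delta$. If $\bar g=c\bar f$, let $j\leq e/4$ be the multiplicity of $[1:c]$ as a root of $h_e$. Let $h^{(i)}$ be the $i$-th partial derivative of $h$ with respect to $g$. Then $\deg h^{(j)}=(e-j)d$. The identity $df\wedge dh^{(i)}=h^{(i+1)}\,df\wedge dg$ gives $\deg h^{(i)}\geq\deg h^{(i+1)}+\delta-d$ for $i<j$. Hence
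\[
\deg h\geq(e-2j)d+j\delta\geq e\delta/2\geq2\delta .
\]
Both cases contradict \eqref{eq: upper}.

So $h$ is constant and $R=\Lambda[s]$. The space $\Lambda\oplus Ls=\partial^{-1}(L)$ is $\Gamma$-stable, so we may choose $s$ with $Ls$ stable. Then $Lf+Lg+Ls$ is stable and generates $R$.
\end{proof}

\section{The case of fibrations by surfaces}\label{sec: surfaces}

Assume that $\Lambda=L[t]$, and let $(V,E)$ be the surface pair over $K$ given by Proposition~\ref{prop: mmp}. The curve $E$ is smooth of genus zero. Let $N\subset G^+$ be the subgroup fixing $t$, so that $G^+/N$ is cyclic. Let $\overline N$ be its image in $\Aut(E_{\overline K})=\PGL_2(\overline K)$.

\begin{lemma}\label{lem: generic surface}
The group $\overline N$ contains a Klein four-group. Geometrically, $(V,E)$ is a plane with a line, or a smooth quadric with a smooth hyperplane section.
\end{lemma}

\begin{proof}
Over $\C(t)$, the curve $E$ has no $G^+$-stable reduced divisor of degree one or two. Indeed, such a divisor has at most two places above $t=\infty$. The group $G^+$ would fix them, contrary to Lemma~\ref{lem: flags}.

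If $\overline N$ were trivial, then $N$ would lie in the inertia group of $E$. It would be central, and $G^+$ would be abelian. If $\overline N$ were nontrivial cyclic, or dihedral of order at least six, then the two fixed points of its characteristic cyclic subgroup would form a stable divisor of degree two. Every other finite subgroup of $\PGL_2$ contains a Klein four-group.

The different of $(V,E)$ is supported exactly at the singular points of $V$. Its coefficients are at least $1/2$ and its degree is less than $2$, so there are at most three such geometric points. Their number is even, because all orbits of a Klein four-group on $\P^1$ have even length. It is not two by the first paragraph. So $V$ is smooth, and adjunction gives $aE^2=2$. Since $-K_V\sim(a+1)E$, the result follows.
\end{proof}

Let $W$ be a $\Gamma$-stable complement of $K$ in $\H^0(V,E)$. It has dimension two or three and generates $R\otimes_\Lambda K$. The $L[t]$-module $R$ is free, with basis the monomials not divisible by the leading monomial of $t$. Its submodule $M=R\cap W$ has finite rank, so it is free of finite type.

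There is a $\Gamma$-stable $L$-subspace $M_0\subset M$ with $M=L[t]\otimes M_0$. To see this, extend $M$ to an equivariant vector bundle on $\P^1$, and let $M_{\leq n}$ be the space of sections with a pole of order at most $n$ at infinity. Take the sum over $n$ of stable complements of $M_{\leq n-1}+tM_{\leq n-1}$ in $M_{\leq n}$. It has the required property by Grothendieck's splitting theorem.

The next lemma adapts an observation of Kraft and Russell on families of plane actions of non-commutative groups \cite[\S3]{KrR14}. Here the special fibers are not known in advance.

\begin{lemma}\label{lem: special fibers}
For every $c\in\C$, the fiber $F_c=\{t=c\}$ is integral. The closure $Z_c$ of its image in $\Spec\Sym M_0$ is a surface, and lies in no linear hyperplane.
\end{lemma}

\begin{proof}
A factor of $t-c$ is a unit on $X_K$, so it lies in $\C[t]$ by Lemma~\ref{lem: generic surface}. Hence $F_c$ is integral. Since $R/M$ is torsion-free, $M_0$ injects into $\mathcal O(F_c)$. This gives the last assertion, and shows that the non-cyclic group $N$ acts faithfully on $Z_c$. In particular $Z_c$ is not a point.

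Suppose that $Z_c$ is a curve. Its normalization is not $\A^1$, so it has a nonzero class in $\H^1(-,\Q)$. Pull this class back to the normalization of $F_c$, cap it with the fundamental class, and push it forward. We get a Borel--Moore class in $\H_3^{\mathrm{BM}}(F_c,\Q)$. It is nonzero on the smooth locus, because a dominant morphism of smooth varieties is injective on $\H^1(-,\Q)$.

Choose a finite set $\Sigma\ni c$ outside which $t$ is a topological fibration, and put $U=t^{-1}(\C\setminus\Sigma)$. As $X$ is contractible,
\[
\bigoplus_{b\in\Sigma}\H_3^{\mathrm{BM}}(F_b,\Q)=\H^3(X,U;\Q)=\H^2(U,\Q).
\]
The general fiber is simply connected, so the last group is the monodromy-invariant part of its second cohomology. This vanishes for the plane. It also vanishes for the quadric: $\Cl(V)$ is generated by $E$ because $X_K$ is factorial, so the monodromy exchanges the two rulings. This is a contradiction.
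\end{proof}

\begin{proposition}\label{prop: surfaces}
If $\Lambda=L[t]$, then $\Gamma$ is linearizable.
\end{proposition}

\begin{proof}
We show that $Lt+M_0$ generates $R$ in the case of the plane, and that $M_0$ does in the case of the quadric. This may be checked over $\C$. We use the following fact. A morphism of torsion-free $\C[t]$-modules is an isomorphism if it is one over $\C(t)$ and is injective modulo every $t-c$. For the plane, Lemma~\ref{lem: special fibers} lets us apply it to $(\Sym M_0)[t]\to R$.

For the quadric, the kernel of this map is generated by an irreducible semi-invariant $\Phi$, of degree two in $M_0$. The characters of $G^+$ have odd order. So a Sylow $2$-subgroup of $N$ fixes $\Phi$ and has determinant one on $M_0$. It therefore acts faithfully on the conic $E$, and contains a Klein four-group $\Pi$ by Lemma~\ref{lem: generic surface}. There is a basis $x_1,x_2,x_3$ of $M_0$ affording the three nontrivial characters of $\Pi$, and
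\[
\Phi=b_1x_1^2+b_2x_2^2+b_3x_3^2-b_0,\qquad b_i\in\C[t]\setminus\{0\}.
\]
The only $\Pi$-stable affine planes are the planes $x_i=0$. So $Z_c$ is not a plane, and $\Phi|_{t=c}$ generates its ideal. It follows that $R=\C[t,x_1,x_2,x_3]/(\Phi)$.

The scheme $X^\Pi=\{b_0=0\}$ is a reduced point, so $b_0$ has degree one. For $i\geq1$, the curve $\{b_ix_i^2=b_0\}$ is the fixed locus of an involution, so it is an affine line. If $b_i$ had a root, then either this curve would be reducible, or the nonconstant function $t$ would omit a value on it. Hence $b_1,b_2,b_3$ are constant, and $t\in\C[x_1,x_2,x_3]$.
\end{proof}

\section{The case of Fano compactifications}\label{sec: fano}

Assume that $\Lambda=L$, and let $(V,E)$ be given by Proposition~\ref{prop: mmp}. The spaces $R_n=\H^0(V,nE)$ form a $\Gamma$-stable filtration of $R$. Over $\C$, put
\[
\mathcal X=\Spec\bigoplus_{n\geq0}R_ns^n,\qquad C=\{s=0\}=\Spec\gr R .
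\]
Then $\mathcal X\setminus C=X\times\Gm$, and $\Gm$ contracts $\mathcal X$ to the vertex $0\in C$.

We recall the structure of the cone $C$; see \cite{Wat81,Kol04} and \cite[\S2]{LX20}. Since $\Cl(V)=\Z E$, the ring of $\mathcal X$ is the Cox ring of the klt Fano variety $V$. It is factorial and Cohen--Macaulay, so $C$ is Gorenstein. Since $(V,E)$ is plt, $C$ is normal and
\[
\gr R=\bigoplus_{n\geq0}\H^0(E,\lfloor n\Theta\rfloor),\qquad\Theta=E|_E .
\]
Let $B_1,\dots,B_r$ be the curves along which $\Theta$ is not integral, and let $m_j\geq2$ be the corresponding denominators. The different is $\Delta=\sum(1-1/m_j)B_j$. The pair $(E,\Delta)$ is klt and $-(K_E+\Delta)\sim_\Q a\Theta$. Thus $C$ is klt, hence canonical.

Let $\mathcal D$ be the group of $\Q$-divisors generated by the integral divisors on $E$ and the $B_j/m_j$, modulo principal divisors. Then
\begin{equation}\label{eq: class group}
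\mathcal D/\Cl(E)=\bigoplus_j\Z/m_j,\qquad\Cl(C)=\mathcal D/\Z\Theta .
\end{equation}

Put $C^*=C\setminus\{0\}$, and let $C^\circ$ be its smooth locus. Each fiber of $C^*\to E$ is one $\Gm$-orbit. Along the fiber over $P$, the cone is analytically the product of a disc and a surface germ that is smooth or Du Val. Let $\pi_P$ be the local fundamental group of this germ. The group $\pi=\pi_1(C^\circ)$ is finite \cite{Bra21}. Let $A$ be its abelianization and let $A_P\subset A$ be the image of $\pi_P$.

The contractibility of $X$ enters through the next lemma.

\begin{lemma}\label{lem: topology}
The surface $E$ has Picard number one. Moreover $\H_2(C^\circ,\Z)=0$ and $A=\bigoplus_{P\in E}A_P$.
\end{lemma}

\begin{proof}
Let $\psi$ be the complex of integral nearby cycles of $s\colon\mathcal X\to\A^1$; see \cite{Dim04}. As $s$ is homogeneous, its Milnor fiber at $0$ is homeomorphic to $X$. So $R\Gamma(C,\psi)=\psi_0=\Z$. The general fiber of $s$ is smooth, so $\psi$ is self-dual up to a shift by six. Hence $R\Gamma_c(C,\psi)$ and $R\Gamma_{\{0\}}(C,\psi)$ are both $\Z[-6]$. It follows that
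\[
\H^i(C^*,\psi)=0\quad(1\leq i\leq4),\qquad\H^4_c(C^*,\psi)=0 .
\]

Let $\Sigma=C^*\setminus C^\circ$, a finite union of orbits. The Milnor fiber of a Du Val point is a bouquet of $2$-spheres. So on $C^*$ there is a distinguished triangle $\Z\to\psi\to\mathcal F[-2]$, where $\mathcal F$ is a local system of free abelian groups on $\Sigma$. Its long exact sequence gives
\[
\H^2(C^*,\Z)=0,\qquad\H^3(C^*,\Z)\simeq\H^0(\Sigma,\mathcal F).
\]
The link of $C$ is a compact oriented rational homology $5$-manifold, so $b_3(C^*)=b_2(C^*)=0$. The free group $\H^0(\Sigma,\mathcal F)$ thus vanishes, and so does $\H^3(C^*,\Z)$. The rational Gysin sequence of $C^*\to E$ now gives $b_2(E)=1$.

Next, $\H_2(C^\circ,\Z)=\H^4_c(C^\circ,\psi)$ is a quotient of $\H^3_c(\Sigma,\psi)=\H^1_c(\Sigma,\mathcal F)$. Each component of $\Sigma$ is a cylinder, so the last group is isomorphic to $\H^0(\Sigma,\mathcal F)=0$.

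Finally, the local cohomology sheaves of $\Z$ along $\Sigma$ vanish in degrees at most two. In degree three, the stalk over $P$ is $\Hom(\pi_P,\Q/\Z)$. The vanishing of $\H^2(C^*,\Z)$ and $\H^3(C^*,\Z)$ shows that restriction is an isomorphism
\[
\Hom(A,\Q/\Z)=\H^2(C^\circ,\Z)\ \xrightarrow{\ \sim\ }\ \bigoplus_P\Hom(\pi_P,\Q/\Z)^{\mathrm{inv}},
\]
where invariants are taken under the monodromy along the orbit. Dualizing gives $A=\bigoplus A_P$.
\end{proof}

By \eqref{eq: class group} the group $\Cl(C)$ is finite, so Kummer theory identifies it with the dual of $A$. We now use the existence of a $\Ga$-action on $X$.

\begin{lemma}\label{lem: rank}
For every prime $p$, the $\mathbb F_p$-vector space $A/pA$ has dimension at most two.
\end{lemma}

\begin{proof}
We may assume that the vertex is singular. The top part of $\partial/\partial x$ is a nonzero homogeneous locally nilpotent derivation of $\gr R$. Let $\widetilde C$ be the normalization of $C$ in the universal cover of $C^\circ$. It is again a klt cone, so its base is a rational surface. Since $\Ga$ is simply connected, its action lifts to $\widetilde C$ and commutes with $\pi$. The lifted derivation is homogeneous.

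Its kernel $Q$ is a graded algebra of transcendence degree two. The group $\pi$ acts faithfully on $Q$, because an element acting trivially is a translation of finite order of the generic orbit. By L\"uroth's theorem, the field of degree-zero fractions of $Q$ is $\C(\P^1)$. Let $Z$ be the kernel of $\pi\to\PGL_2(\C)$. For $\zeta\in Z$ and homogeneous $q\in Q$, the fraction $\zeta(q)/q$ is fixed by $\zeta$. It is therefore a root of unity, and it depends only on $\deg q$. So $Z$ is central in $\pi$.

Every finite subgroup of $\PGL_2(\C)$ is generated by two elements. If $\dim A/pA\geq3$, then some $\zeta\in Z$ and some $\gamma\in\pi$ have independent images in $A/pA$. They commute, and the composite $\Z^2\to\pi\to A/pA$ is nonzero on $\H_2(-,\Z)$. But $\H_2(\pi,\Z)$ is a quotient of $\H_2(C^\circ,\Z)=0$.
\end{proof}

\begin{lemma}\label{lem: fixed points}
If $P\in E$ is not fixed by $G^+$, then $A_P=0$. If $P$ is fixed, then $P\notin\Delta$, the germ $(E,P)$ is of type $\frac1n(1,1)$ for some $n\geq1$, and $|A_P|$ divides $\gcd(2,n)$.
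\end{lemma}

\begin{proof}
The group $G^+$ permutes the summands $A_P$, and its nontrivial orbits have length at least three. So the first assertion follows from Lemma~\ref{lem: rank}.

Let $P$ be fixed, and write $(E,P)=(\C^2,0)/J$ with $J\subset\GL_2(\C)$ small. Blowing up the origin produces a $G^+$-stable curve $\P^1/J$ over $E$. The cover $\P^1\to\P^1/J$ has at most three branch points, so it has none by Lemma~\ref{lem: flags}. Thus $J=\mu_n$ consists of scalars.

Suppose that $P\in\Delta$. By the same lemma, the preimage of $\Delta$ in $\C^2$ has at least four tangent lines. Its multiplicity is then at least $2$, which is impossible for a klt pair. So $\Theta$ is integral near $P$, where $C^*$ has the form $(\C^2\times\Gm)/\mu_n$. Hence $\pi_P$ is a subgroup of $\mu_n$. It lies in $\SL_2(\C)$, so its order divides $2$.
\end{proof}

\begin{proposition}\label{prop: boundary}
We have $E\simeq\P(1,1,n)$ for some $n\geq1$. The group $G^+$ fixes at most one point of $E$, and $|A|\leq2$.
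\end{proposition}

\begin{proof}
The surface $E$ is a log del Pezzo surface of Picard number one. It has at most four singular points \cite[Th.~1.1]{Bel09}, and the orders $n_P$ of their local fundamental groups satisfy $\sum(1-1/n_P)\leq3$ \cite{KMc99}.

Let $S$ be its minimal resolution, and write $\Cl(E)=\Z\oplus T$ with $T$ finite. Since $\Pic(S)$ is unimodular, there is an exact sequence
\[
\Cl(E)\longrightarrow\bigoplus_P\Cl(\widehat{\mathcal O}_{E,P})\longrightarrow\mathrm{Ext}^1(T,\Z)\longrightarrow0 .
\]
So the $p$-rank of the middle group is at most $1+2\dim T/pT$. By \eqref{eq: class group}, $T$ injects into $\Cl(C)$, and a class that is Cartier at $P$ is trivial on $A_P$. By Lemma~\ref{lem: fixed points}, $T$ therefore embeds in a sum of groups $\Z/2$, one for each fixed singular point with $n_P$ even.

Suppose that some singular point $Q$ is not fixed. Its orbit has length at least three, so at most one singular point is fixed. Either $T=0$, or $T=\Z/2$ and the fixed point contributes one to the $2$-rank above. In both cases the orbit of $Q$ contributes at most two to each $p$-rank. So $Q$ has trivial local class group, and is of type $E_8$. The inequality on the $n_P$ leaves no room for a fourth singular point. Then $K_E^2=K_S^2=10-25<0$, which is absurd.

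Hence all singular points are fixed, and each has a single exceptional curve. These curves and $K_S$ span $\Pic(S)_\Q$, so $G^+$ acts trivially on $\Pic(S)$. It then preserves every negative curve. By Lemma~\ref{lem: flags}, a ruling of $S$ cannot have a reducible fiber. So $S$ is $\P^2$ or a Hirzebruch surface, and $E\simeq\P(1,1,n)$.

If there were two fixed points, there would be a stable line or ruling containing a fixed point, again contrary to Lemma~\ref{lem: flags}. The bound on $A$ follows from Lemma~\ref{lem: fixed points}.
\end{proof}

It remains to control the curves $B_j$. Put $G'=[G^+,G^+]\neq1$.

\begin{proposition}\label{prop: fano}
If $\Lambda=L$, then $\Gamma$ is linearizable.
\end{proposition}

\begin{proof}
\emph{Step 1: equations of $C$.}
Let $u,v,w$ be coordinates of weights $1,1,n$ on $E$, and let $F_j$ be an equation of $B_j$. If $G^+$ fixes a point $P$, we take $P=\{u=v=0\}$. The maximal abelian cover of $C^\circ$ has ring of functions
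\[
\bigoplus_{M\in\mathcal D}\H^0(E,\lfloor M\rfloor)=\C[u,v,w,t_1,\dots,t_r]/(t_j^{m_j}-F_j)_j ,
\]
and $\gr R$ is the subring of $A$-invariants. If $A\neq0$, then $A=A_P$ fixes a point with $u=v=0$ and $wt_1\cdots t_r\neq0$. So it fixes $w$ and the $t_j$, and acts by $\pm1$ on $(u,v)$.

Thus $\gr R$ is generated by a subspace $W$ and some further elements, as follows.
\begin{enumerate}[(a)]
\item There is no fixed point. Then $n=1$, $W=\langle u,v,w\rangle$, and the further generators are the $t_j$.
\item There is a fixed point and $A=0$. Then $W=\langle u,v\rangle$, and the further generators are $w$ and the $t_j$.
\item There is a fixed point and $|A|=2$. Then $W=\langle u^2,uv,v^2\rangle$, and the further generators are $w$ and the $t_j$.
\end{enumerate}
The relations are $t_j^{m_j}=F_j$, together with a nondegenerate quadratic relation $q\in\Sym^2W$ in case (c).

The space $W$ is an irreducible $G^+$-module. In case (a) this is because there is no fixed point, and otherwise it follows from Lemma~\ref{lem: flags}. In cases (b) and (c) we choose $w$ semi-invariant. Since $\Cl(C)$ is cyclic, \eqref{eq: class group} shows that no prime divides three of the $m_j$. So $G^+$ preserves each $B_j$, and each $t_j$ is semi-invariant. Therefore $G'$ fixes the further generators and embeds in $\SL(W)$.

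There is a $p$-subgroup $\Pi\subset G'$ with $W^\Pi=0$. Indeed, let $N$ be a minimal normal subgroup of $G^+$ contained in $G'$. Then $W^N=0$ by irreducibility. If $N$ is abelian, it is a $p$-group. Otherwise, by the classification of finite subgroups of $\SL_2(\C)$ and $\SL_3(\C)$, we have $\dim W=3$ and $N$ is $A_5$ or $\PSL_2(7)$. We then take a Klein four-group in $N$.

\smallskip
\emph{Step 2: the fixed scheme of $\Pi$.}
Lift the generators to $R$, equivariantly for $G^+$. This embeds $X$ in an affine space, where its ideal is generated by polynomials whose leading forms are the relations above. The fixed scheme $X^\Pi$ is obtained by setting $W=0$.

In case (a), $X^\Pi$ is defined in $\A^r$ by $r$ equations with leading forms $t_j^{m_j}$. Its length is $\prod m_j$. It is a reduced point, so $r=0$ and $\gr R$ is a polynomial ring.

In cases (b) and (c), the lifts of the first $r$ relations define, for $W=0$, a scheme $X_0\subset\A^{r+1}$. Their leading forms are $t_j^{m_j}-c_jw^{k_j}$, where $c_j\neq0$ because $P\notin B_j$. These forms define a reduced complete intersection curve $C_0$. It is irreducible, being the closure of the orbit over $P$. Hence $\gr\mathcal O(X_0)=\mathcal O(C_0)$ is a domain.

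The scheme $X^\Pi$ is cut out in $X_0$ by one function $\varphi$, which is zero in case (b). If $\varphi=0$, then $X_0\simeq\A^1$, and the leading form of a coordinate generates $\mathcal O(C_0)$. If $\varphi\neq0$, then $X^\Pi$ is a reduced point. The leading form of $\varphi$ then generates an ideal of colength one in $\mathcal O(C_0)$. Either way, $C_0$ is smooth at the origin.

By the Jacobian criterion, either $r=0$, or $r=k_1=1$ and $w$ can be eliminated. So $\gr R$ is a polynomial ring in case (b). In case (c) it is $(\Sym W)[\tau]/(q)$, where $\tau$ is fixed by $G'$.

\smallskip
\emph{Step 3: conclusion over $L$.}
Choose a $\Gamma$-stable minimal homogeneous generating space of $\gr R$ over $L$, and lift it equivariantly to $U\subset R$. Then $U$ generates $R$. In cases (a) and (b) it has dimension three, and we are done.

In case (c), write $U=U'\oplus L\tau$, where $L\tau=U^{G'}$ and $U'$ is $\Gamma$-stable. Over $\C$, the space $U'$ lifts $W$. The hypersurface $X\subset\Spec\Sym U$ has a $G'$-invariant equation with leading form $q$. By invariance it has no term linear in $U'$. For degree reasons it is therefore $q+\varphi(\tau)$. We have $\varphi\neq0$ since $X$ is smooth. Then $X^\Pi=\{\varphi=0\}$ is a reduced point, so $\varphi$ has degree one. Hence $U'$ generates $R$.
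\end{proof}

\section{Linearization and uniqueness of forms}\label{sec: forms}

We now put the three cases together. Theorem~\ref{main A} is the case $\Gamma=G$ of the following statement.

\begin{theorem}\label{th: semilinear}
Let $L$ be a field of characteristic zero and let $\Gamma$ be a finite group of ring automorphisms of $L[x,y,z]$. Assume that the subgroup $G$ acting trivially on $L$ has no abelian subgroup of index at most two. Then $L[x,y,z]$ is generated by a $\Gamma$-stable $L$-subspace of dimension three.
\end{theorem}

\begin{proof}
The action is defined over a finitely generated $\Gamma$-stable subfield of $L$ on which $\Gamma/G$ acts faithfully. So we may assume that $L\subset\C$. By Lemma~\ref{lem: Gplus}, $G^+$ is not abelian. Choose an admissible subalgebra of maximal transcendence degree. According as this degree is two, one or zero, apply Proposition~\ref{prop: lines}, \ref{prop: surfaces} or \ref{prop: fano}.
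\end{proof}

\begin{theorem}\label{th: forms}
Let $\k$, $G$ and $X$ be as in Theorem~\ref{main B}. Then $X$ is equivariantly isomorphic to a representation of $G$, and every $(\k,G)$-form of $X$ is equivariantly isomorphic to $X$.
\end{theorem}

\begin{proof}
Let $L/\k$ be a finite Galois extension such that $X_L\simeq\A^3_L$ and $G_L$ is constant. Apply Theorem~\ref{th: semilinear} to $\Gamma=G(L)\rtimes\Gal(L/\k)$. By Galois descent, the resulting subspace comes from a three-dimensional $G$-stable subspace of $\mathcal O(X)$ that generates it. This proves the first assertion.

The same applies to any $(\k,G)$-form $X'$ of $X$, so both are representations. An equivariant isomorphism $X_{\overline\k}\to X'_{\overline\k}$ sends the origin to a fixed vector. Its differential there is an isomorphism of representations over $\overline\k$. By the Noether--Deuring theorem, $X$ and $X'$ are isomorphic representations over $\k$.
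\end{proof}

We end by spelling out the result over the real numbers.

\begin{example}
Let $X$ be a real variety with $X_\C\simeq\A^3_\C$, and let $G\subset\Aut_\R(X)$ be a finite group with no abelian subgroup of index at most two. By Theorem~\ref{th: forms}, there is an isomorphism $X\simeq\A^3_\R$ carrying $G$ into $\mathrm O(3)$. The image is irreducible, since $\mathrm O(2)\times\mathrm O(1)$ has an abelian subgroup of index two.

So $G$ is one of seven groups: the rotation groups of the tetrahedron, the cube and the icosahedron, their products with $\{\pm1\}$, and the full symmetry group of the tetrahedron. Taking differentials shows that these remain pairwise non-conjugate under polynomial automorphisms. Hence $\Aut(\A^3_\R)$ has exactly seven conjugacy classes of finite subgroups with no abelian subgroup of index at most two, and each of these actions has a single equivariant real form. In particular, $\PSL_2(7)$ acts faithfully on $\A^3_\C$ but on none of its real forms.
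\end{example}

\end{document}
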